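\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[letterpaper,margin=1.25in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\ch}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\newcommand{\cesE}{\mathop{\mathbb{E}}\displaylimits}
\newcommand{\Folner}{F\o lner}

\title{Monochromatic Pythagorean Pairs in Every Integral Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Pythagorean pairs are partition regular in every infinite
integral domain of characteristic different from $2$, and that every
two-coloring of such a domain has a monochromatic Pythagorean triple. This
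includes the polynomial rings $\F_p[t]$. In countable domains we obtain
density theorems for $ax^2+by^2=cz^2$ whenever $ac$ is a square, and for
$x^2+y^2w^2=z^2$. All of these follow from a zero--one law for correlations of
multiplicative characters of a field, whose proof uses no number theory.
\end{abstract}

\maketitle

\section{Introduction}

Let $R$ be an infinite integral domain with field of fractions $K$, and put
$R_*=R\setminus\{0\}$. An equation is \emph{partition regular over $R$ with
respect to} some of its variables if, for every finite coloring of $R_*$, it
has a solution in $R_*$ in which those variables are distinct and share a
color. The central example, which goes back to Erd\H{o}s and Graham, is
\begin{equation}\label{eq:pyth}
x^2+y^2=z^2 .
\end{equation}
Over $\Z$, Frantzikinakis, Klurman and Moreira \cite{FKM1} proved that
\eqref{eq:pyth} is partition regular with respect to any two variables. Heule,
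Kullmann and Marek \cite{HKM} proved that, with two colors, all three variables
can be given the same color.

The proof in \cite{FKM1} depends on the distribution of the primes and on the
inverse theorem for the Gowers norms, and carrying it to other rings has been a
problem in its own right. There are partial results for rings of integers
\cite{Sun1,Sun2,DFKS}. We know of none for $\F_p[t]$, where reducing the integer
theorem modulo $p$ helps only if $p$ is large in terms of the number of colors.
In this paper we treat all domains at once.

\begin{thm}\label{thm:color}
Let $R$ be an infinite integral domain of characteristic different from $2$.
Then \eqref{eq:pyth} is partition regular over $R$ with respect to any two of
its variables. Moreover, every two-coloring of $R_*$ has a monochromatic
solution of \eqref{eq:pyth} in distinct elements.
\end{thm}

In characteristic $0$ this follows from the results over $\Z$, so its content
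is in positive characteristic. The next two theorems do not reduce to $\Z$ in
any characteristic. The coefficients may be arbitrary elements of $R$, and a
dense subset of $R_*$ need not meet $\Z$. Here \emph{dense} means of positive
upper multiplicative density, as defined in Section~\ref{sec:notation}.

\begin{thm}\label{thm:pairs}
Let $R$ be a countably infinite integral domain of characteristic different
from $2$. Let $a,b,c\in R_*$, with $ac$ a square in $K$. Then every dense set
$A\subseteq R_*$ contains distinct $x,y$ such that
\[
ax^2+by^2=cz^2\quad\text{for some }z\in R_*.
\]
\end{thm}

\begin{thm}\label{thm:quad}
Let $R$ be as in Theorem~\ref{thm:pairs}, and let $A,B\subseteq R_*$ be dense.
Then $x^2+y^2w^2=z^2$ for some $x,y,z\in A$ and $w\in B$.
\end{thm}

Over $\Z$, Theorem~\ref{thm:pairs} is due to Frantzikinakis, Klurman and
Moreira \cite{FKM2}, and Theorem~\ref{thm:quad} to Leng, McNamara and Mountakis
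\cite{LMM}. Further examples appear in the appendix. Each of them comes from a
parameterization by rational functions, such as
\begin{equation}\label{eq:param}
\left(n^2-\tfrac14\right)^2+n^2=\left(n^2+\tfrac14\right)^2 ,
\end{equation}
and the following definition describes the parameterizations that we can use.

\begin{defn}
A tuple $(P_1,\ldots,P_r)$ of rational functions in $K(n)$ is
\emph{admissible} if each $P_i$ is a product of integer powers of
\begin{enumerate}
\item polynomials $n+u$ with $u\in K$, and
\item at most one monic irreducible quadratic $Q\in K[n]$, the same for all
$i$.
\end{enumerate}
We write $\deg P_i$ for the degree of the numerator minus that of the
denominator.
\end{defn}

Our main theorem holds in every characteristic.

\begin{thm}\label{thm:main}
Let $R$ be a countably infinite integral domain, let $(P_1,\ldots,P_r)$ be
admissible, and let $A\subseteq R_*^r$ be dense. Then for infinitely many
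$n\in K$ there is $(k_1,\ldots,k_r)\in A$ such that
\[
\bigl(k_1P_1(n),\ldots,k_rP_r(n)\bigr)\in A .
\]
For each such $n$, the $k_i$ can be taken divisible by any given element of
$R_*$.
\end{thm}

The Furstenberg correspondence and the spectral theorem turn this into a
question about the compact group $\M$ of homomorphisms $K^*\to\mathbb S^1$.
Recall that a \emph{mean} on $K$ is a positive linear functional $\nu$ on
$\ell^\infty(K)$ with $\nu(1)=1$. We write $\E_n$ for $\nu$ applied in the
variable $n$. For a suitable mean, every correlation that we need is either $0$
or $1$.

\begin{thm}\label{thm:zeroone}
Every countably infinite field $K$ has a mean, vanishing on finite sets, with
the following property. Let $(P_1,\ldots,P_r)$ be admissible, and let $\sigma$
be a finite Borel measure on $\M^r$. Then there is a Borel set $\Sigma_0$ with
\[
(1,\ldots,1)\in\Sigma_0\subseteq
\bigl\{(f_1,\ldots,f_r)\in\M^r: f_1^{\deg P_1}\cdots f_r^{\deg P_r}=1\bigr\}
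\]
such that, for every $\rho\in L^1(\sigma)$,
\[
\cesE_n\int \rho\cdot f_1(P_1(n))\cdots f_r(P_r(n))\,d\sigma
=\int_{\Sigma_0}\rho\,d\sigma .
\]
\end{thm}

One step of the proof resembles the main idea of \cite{LMM}, which we use to
deduce Theorem~\ref{thm:quad}. If a correlation contains a
free dilation parameter, one can average over it and apply van der Corput's
inequality, after which only eigenfunctions matter. In \cite{LMM} the parameter
is the variable $w$ of the equation. We build one into the averaging instead.
If the mean is dilation invariant and $h_0\cdots h_d=1$, then
$\E_n\prod_jh_j(n+a_j)$ is unchanged when every $a_j$ is multiplied by $t$.
Averaging over $t$ reduces matters to eigenfunctions, provided that the slopes
$a_j$ are generic. To make them generic, we choose a mean under which $n$ has
the same law as $s+1/n$, where $s$ and $n$ are sampled in turn. The identity
\begin{equation}\label{eq:blowup}
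s+\frac1n+u=\frac{(s+u)\left(n+\frac1{s+u}\right)}{n}
\end{equation}
then trades the fixed slopes $u$ for the moving slopes $1/(s+u)$. The same
property of the mean takes the place of the concentration estimates in
\cite{FKM1,LMM}.

We do not prove that \eqref{eq:pyth} has monochromatic solutions when there are
three or more colors. Nor does the method handle two different irreducible
quadratics.

\subsection{Related results}

Frantzikinakis and Host \cite{FH} introduced the spectral approach to quadratic
pairs and treated equations such as $16x^2+9y^2=z^2$. Sun \cite{Sun1,Sun2}
extended their work to the Gaussian integers and to other number fields, for
equations parameterized by products of linear forms. Pythagorean pairs over
$\Z$ needed, in addition, concentration estimates for pretentious multiplicative
functions \cite{FKM1,FKM2}. Donoso, Ferr\'e Moragues, Koutsogiannis and Sun
\cite{DFKS} obtained partition regularity results in the rings of integers of
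imaginary quadratic fields. See \cite{Fsurvey} for a survey. Leng \cite{Leng}
gave a new proof of the two-color theorem over $\Z$, and Azevedo and Moreira
\cite{AM} found Pythagorean triples on which finitely many completely
multiplicative functions are close to $1$.

Several steps below have precedents. Averages on a field that are invariant
under all affine maps were used by Bergelson and Moreira \cite{BMo}. Dilation
invariance of correlations is the strong stationarity exploited in \cite{FH2}.
Claim~\ref{cl:wm} is Furstenberg's argument for weakly mixing extensions
\cite{Fu77}, and Claim~\ref{cl:disjoint} is a variant of his theorem that weakly
mixing systems are disjoint from distal ones \cite{Fu67}. Claim~\ref{cl:slopes}
is an instance of the principle that joint ergodicity can be tested on
eigenfunctions, due to Peluse \cite{Pel} and Frantzikinakis \cite{Fjoint} and
extended to other groups in \cite{BF}. In Claim~\ref{cl:quadratic} we remove
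the quadratic factor using multiplicativity of the norm, as in \cite{FH},
together with the idempotent form of van der Corput's lemma; compare
\cite{BMc}.

\subsection{Statement of AI use}
This paper, including its proofs, was produced by an AI system.

\subsection{Notation and Preliminaries}\label{sec:notation}

Unless we say otherwise, $R$ and $K$ are countably infinite. For a finite set
$\Phi$, the symbol $\E_{k\in\Phi}$ denotes the normalized average. A function is
one-bounded if its absolute value is at most $1$.

A multiplicative \Folner{} sequence in $R_*^r$ is a sequence of finite sets
$\Phi_N$ with $|k\Phi_N\triangle\Phi_N|/|\Phi_N|\to0$ for every $k\in R_*^r$. A
set $A\subseteq R_*^r$ is \emph{dense} if $\limsup_N|A\cap\Phi_N|/|\Phi_N|>0$
for some such sequence. In any finite coloring, some color class is dense. We
also fix a \Folner{} sequence $(\Theta_N)$ for the additive group of $K$, with
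$0\notin\Theta_N$. For $a\ne0$, the sequence $(a\Theta_N)$ is again \Folner{}.

We use the Furstenberg correspondence in the following form. For a dense set
$A\subseteq R_*^r$ there are an ergodic action $(T_q)$ of $\Gamma=(K^*)^r$ on a
probability space $(X,\mu)$ and a set $E$ with $\mu(E)>0$ such that, for all
finite $I,J\subseteq\Gamma$,
\begin{equation}\label{eq:corr}
\mu\Bigl(\bigcap_{q\in I}T_q^{-1}E\Bigr)>0
\ \Longrightarrow\
kI\subseteq A\text{ and }kJ\subseteq R_*^r\text{ for some }k\in\Gamma .
\end{equation}
The same implication holds for $X\setminus E$ and $R_*^r\setminus A$. To see
this, let $\omega_0\in\{0,1,2\}^\Gamma$ equal $1$ on $A$, $2$ on
$R_*^r\setminus A$, and $0$ elsewhere. Let $X$ be its orbit closure and let
$E=\{\omega:\omega(1)=1\}$. Averaging along a subsequence of $(\Phi_N)$ gives
an invariant measure that is concentrated on $\{1,2\}^\Gamma$ and charges $E$.
Take $\mu$ to be an ergodic component with both properties. Every cylinder of
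positive measure meets the orbit of $\omega_0$, which gives \eqref{eq:corr}.

We write $T_qF=F\circ T_q$. By the spectral theorem, each $F\in L^2(\mu)$ has a
finite positive measure $\sigma_F$ on $\M^r$ with
\[
\langle T_qF,F\rangle=\int f_1(q_1)\cdots f_r(q_r)\,d\sigma_F
\quad\text{and}\quad
\sigma_F(\{(1,\ldots,1)\})\ge\Bigl|\int F\,d\mu\Bigr|^2 .
\]
For $H\in L^2(\mu)$, the same formula gives $\langle T_qF,H\rangle$ if
$\sigma_F$ is multiplied by a suitable $\rho\in L^1(\sigma_F)$. If $H$ is
orthogonal to all eigenfunctions, then the averages of
$|\langle T_qF,H\rangle|$ tend to $0$ along every \Folner{} sequence
\cite[Chapter~2]{KL}.

Actions of the additive group of $K$ are written $(S_u)_{u\in K}$. A
\emph{factor} is an invariant sub-$\sigma$-algebra, and the \emph{Kronecker
factor} is the one generated by the eigenfunctions. An ergodic system
$(Y,\Y,\mu)$ is \emph{weakly mixing over} a factor $\Y'$ if its relatively
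independent square over $\Y'$ is ergodic. We need the Furstenberg--Zimmer
dichotomy \cite{Fu77,Zim}; see \cite[Chapter~9]{Gla}. It says that if $\Y$ is
not weakly mixing over $\Y'$, then there is a factor $\Y''\supsetneq\Y'$ such
that $L^2(\Y'')$ is the closed span of invariant closed subspaces of the form
\begin{equation}\label{eq:module}
V=\phi_1L^2(\Y')+\cdots+\phi_\ell L^2(\Y'),
\qquad \E(\phi_i\overline{\phi_j}\mid\Y')=\delta_{ij}.
\end{equation}

Finally, all of our means vanish on finite sets, so we ignore the finitely many
points at which an expression is undefined. In an iterated mean the rightmost
one is taken first, and the order cannot be changed.

\section{Proof of main theorem}

\subsection{Construction of the Mean}

\begin{claim}\label{cl:mean}
There is a mean on $K$, vanishing on finite sets, such that for every
$W\in\ell^\infty(K)$, $t\in K^*$ and $u\in K$,
\begin{align}
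\cesE_nW(tn+u)&=\cesE_nW(n),\label{eq:affine}\\
\cesE_s\cesE_nW(s+1/n)&=\cesE_nW(n).\label{eq:idem}
\end{align}
\end{claim}

\begin{proof}
Let $\mathcal S$ be the set of means satisfying \eqref{eq:affine}. It is
weak-$*$ compact. It is nonempty because the affine group of $K$ is solvable,
hence amenable. A mean in $\mathcal S$ gives the same mass to every point, so it
vanishes on finite sets. For $\nu,\nu'\in\mathcal S$, define
\[
(\nu\circ\nu')(W)=\iint W(s+1/n)\,d\nu'(n)\,d\nu(s).
\]
Since $t(s+1/n)+u=(ts+u)+1/(n/t)$, this mean is in $\mathcal S$.

The operation is associative. Indeed, $(\nu\circ\nu')\circ\nu''$ and
$\nu\circ(\nu'\circ\nu'')$ are obtained by integrating
\[
W\Bigl(s+\frac1n+\frac1m\Bigr)\quad\text{and}\quad
W\Bigl(s+\frac1{n+1/m}\Bigr)=W\Bigl(s+\frac1n+\frac1{-n^2m-n}\Bigr),
\]
respectively, first in $m$ against $\nu''$, then in $n$ and $s$. The first
integrals agree, because $m\mapsto-n^2m-n$ is affine for each $n\ne0$.

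For fixed $\nu'$, the map $\nu\mapsto\nu\circ\nu'$ is continuous. By the
Ellis--Numakura lemma \cite[Theorem~2.5]{HS}, a compact Hausdorff semigroup with
this property contains an idempotent. An idempotent satisfies \eqref{eq:idem}.
\end{proof}

We fix this mean from now on. A mean need not commute with integration, so we
cannot work with one character at a time. Instead, let $\Sigma=\M^r$, let
$\sigma$ be a finite Borel measure on $\Sigma$, and call a continuous map
$h:\Sigma\to\M$ a \emph{random character}. Thus $h(q)$ is a function on
$\Sigma$ for each $q\in K^*$. For a uniformly bounded family
$W(n)\in L^\infty(\sigma)$, define $\E_nW(n)\in L^\infty(\sigma)$ by
\[
\int\rho\,\cesE_nW(n)\,d\sigma=\cesE_n\int\rho\,W(n)\,d\sigma
\qquad(\rho\in L^1(\sigma)).
\]
This operation is positive and $L^\infty(\sigma)$-linear, so
$|\E_nW|^2\le\E_n|W|^2$. It satisfies \eqref{eq:affine} and \eqref{eq:idem}, and
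it is compatible with restricting $\sigma$ to a Borel subset of $\Sigma$. All
identities in $L^\infty(\sigma)$ are understood almost everywhere. Put
\[
\alpha(h)=\cesE_nh(n+1)\overline{h(n)} .
\]

\begin{claim}\label{cl:dichotomy}
For every random character $h$, the function $\alpha(h)$ takes only the values
$0$ and $1$. Moreover,
\begin{equation}\label{eq:basic}
\cesE_nh(n)=\ch_{\{h=1\}}
\quad\text{and}\quad
\cesE_nh(n+u)\overline{h(n+v)}=\alpha(h)\quad(u\ne v).
\end{equation}
\end{claim}

\begin{proof}
By \eqref{eq:affine}, we have $\E_nh(n)=h(t)\,\E_nh(n)$ for each of the
countably many $t\in K^*$. This gives the first identity. The second follows on
replacing $n$ by $(u-v)n-v$. Now \eqref{eq:idem} and \eqref{eq:blowup} give
\[
\alpha(h)=\cesE_s\Bigl[h(s+1)\overline{h(s)}\,
\cesE_nh\bigl(n+\tfrac1{s+1}\bigr)\overline{h\bigl(n+\tfrac1s\bigr)}\Bigr]
=\alpha(h)^2 .\qedhere
\]
\end{proof}

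We call $h$ \emph{flat} if $\alpha(h)=1$ and \emph{oscillating} if
$\alpha(h)=0$. Both properties are preserved by complex conjugation. Given
finitely many random characters, we can split $\Sigma$ into finitely many Borel
pieces on which each of them is flat or oscillating. If $h$ is flat, then
$\E_n|h(n+u)-h(n+v)|^2=0$. In that case we may replace $h(n+u)$ by $h(n+v)$ in
any bounded average over $n$.

\subsection{Independence of the Averages for Generic Slopes}

In this subsection $(Y,\Y,\mu,S)$ is an ergodic action of $(K,+)$ by
homeomorphisms of a compact metric space. We first apply van der Corput's
inequality in the dilation parameter $t$.

\begin{claim}\label{cl:wm}
Suppose that $\Y$ is weakly mixing over $\Y'$. Let $d\ge1$, let
$a_0,\ldots,a_d\in K$ be distinct, and let $\phi_0,\ldots,\phi_d$ be
one-bounded. Then, for each $m$,
\[
\limsup_{N\to\infty}\Bigl|\cesE_{t\in\Theta_N}\int\prod_{j=0}^dS_{ta_j}\phi_j\,d\mu\Bigr|
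\le\|\E(\phi_m\mid\Y')\|_2 .
\]
\end{claim}

\begin{proof}
For $d=1$, the average tends to $\int\phi_0\,d\mu\int\phi_1\,d\mu$ by the mean
ergodic theorem, and the bound follows. Let $d\ge2$ and assume the claim for
$d-1$. The contribution of $\E(\phi_m\mid\Y')$ is at most its $L^2$ norm. It
therefore suffices to show that the average tends to $0$ when
$\E(\phi_m\mid\Y')=0$.

Choose $i\ne m$. By invariance of $\mu$, we may subtract $a_i$ from every slope
and assume that $a_i=0$. Then $a_m\neq0$. By Cauchy--Schwarz and van der Corput's
inequality, for every $L$ the square of the limit superior is at most
\[
\cesE_{u,v\in\Theta_L}\limsup_{N\to\infty}
\Bigl|\cesE_{t\in\Theta_N}\int\prod_{j\ne i}
S_{ta_j}\bigl(S_{ua_j}\phi_j\cdot S_{va_j}\overline{\phi_j}\bigr)\,d\mu\Bigr|.
\]
By the induction hypothesis, this is at most
\[
\cesE_{u,v\in\Theta_L}
\bigl\|\E\bigl(S_{ua_m}\phi_m\cdot S_{va_m}\overline{\phi_m}\mid\Y'\bigr)\bigr\|_2 .
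\]
Consider $\Psi=\phi_m\otimes\overline{\phi_m}$ on the relatively independent
square over $\Y'$. The square of the norm in the last display is
$\langle S_{ua_m}\Psi,S_{va_m}\Psi\rangle$. By Cauchy--Schwarz, the display is
therefore at most $\|\E_{u\in\Theta_L}S_{ua_m}\Psi\|_2$. The relative square is
ergodic and $\int\Psi=\|\E(\phi_m\mid\Y')\|_2^2=0$, so this tends to $0$ as
$L\to\infty$.
\end{proof}

The next claim lets us pass from eigenfunctions to the whole system.

\begin{claim}\label{cl:disjoint}
Suppose that $\Y$ and $\W$ are factors of a common system, and that $\W$ is
independent of the Kronecker factor of $\Y$. Then $\Y$ is weakly mixing over
some factor $\Y'\subseteq\Y$ that is independent of $\W$.
\end{claim}

\begin{proof}
By Zorn's lemma, there is a maximal factor $\Y'\subseteq\Y$ that is independent
of $\W$. Suppose that $\Y$ is not weakly mixing over $\Y'$, and take $\Y''$ from
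the Furstenberg--Zimmer dichotomy. Let $V$ be one of the subspaces in
\eqref{eq:module}. Let $L_0^2(\W)$ be the space of $\W$-measurable functions of
mean zero, and let $\Pi:L_0^2(\W)\to V$ be the orthogonal projection. It
commutes with the action.

We show that $\Pi$ is Hilbert--Schmidt. Take orthonormal bases $(G_k)$ of
$L_0^2(\W)$ and $(\psi_l)$ of $L^2(\Y')$. The functions $\phi_i\psi_l$ form an
orthonormal basis of $V$. The functions $G_k\overline{\psi_l}$ are orthonormal,
because $\W$ and $\Y'$ are independent. By Bessel's inequality,
\[
\sum_{i,k,l}|\langle G_k,\phi_i\psi_l\rangle|^2
=\sum_{i=1}^{\ell}\sum_{k,l}|\langle G_k\overline{\psi_l},\phi_i\rangle|^2\le\ell .
\]

If $\Pi\ne0$, then the compact operator $\Pi\Pi^*$ has a positive eigenvalue.
Its eigenspace is finite dimensional and invariant. Since the acting group is
abelian, this space contains a nonzero eigenfunction $e$ of the action. But
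$\Pi^*e\ne0$, so $e$ correlates with an element of $L_0^2(\W)$, contrary to our
hypothesis. Hence $\Pi=0$ for every $V$. This means that $\Y''$ is independent
of $\W$, which contradicts the maximality of $\Y'$.
\end{proof}

Fix distinct $u_1,\ldots,u_d\in K$. For $s\notin\{-u_1,\ldots,-u_d\}$, put
\begin{equation}\label{eq:slopes}
a_0(s)=0\quad\text{and}\quad a_j(s)=\frac1{s+u_j}\quad(1\le j\le d).
\end{equation}
These $d+1$ slopes are distinct. We write $s\to\infty$ to mean that $s$ leaves
every finite subset of $K$.

\begin{claim}\label{cl:slopes}
For all $\phi_0,\ldots,\phi_d\in L^\infty(\mu)$,
\[
\lim_{s\to\infty}\limsup_{N\to\infty}
\Bigl|\cesE_{t\in\Theta_N}\int\prod_{j=0}^dS_{ta_j(s)}\phi_j\,d\mu
-\prod_{j=0}^d\int\phi_j\,d\mu\Bigr|=0 .
\]
\end{claim}

\begin{proof}
Suppose that the limit superior exceeds $\e>0$ at distinct points
$s_1,s_2,\ldots$. For each $k$, average the images of $\mu$ under the maps
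$y\mapsto(S_{ta_j(s_k)}y)_{0\le j\le d}$ over $t\in\Theta_N$. Let $\lambda_k$ be
a weak-$*$ limit of these measures along a subsequence on which the limit
superior is attained. Passing to a subsequence in $k$, assume that
$\lambda_k\to\lambda$.

All of these measures on $Y^{d+1}$ are invariant under the diagonal action and
have marginals $\mu$. Approximation in $L^1(\mu)$ therefore shows that the
convergence also holds on tensor products of bounded measurable functions. We
will prove that $\lambda$ is the product measure, which is a contradiction.

Let $\Y_j$ be the factor given by the $j$th coordinate, and let $\mathcal K_j$
be its Kronecker factor. We first check that $\mathcal K_0,\ldots,\mathcal K_d$
are independent under $\lambda$. Since eigenfunctions span the Kronecker factor,
it suffices to show that
\begin{equation}\label{eq:eigen}
\int e_0\otimes\cdots\otimes e_d\,d\lambda=\prod_{j=0}^d\int e_j\,d\mu
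\end{equation}
whenever $S_ue_j=\chi_j(u)e_j$ for additive characters $\chi_j$. If
$\chi_1,\ldots,\chi_d$ are trivial, then $e_1,\ldots,e_d$ are constant and
\eqref{eq:eigen} is clear. Otherwise the right side is $0$. The left side, with
$\lambda_k$ in place of $\lambda$, also vanishes unless the character
\[
t\mapsto\prod_{j=1}^d\chi_j\bigl(ta_j(s_k)\bigr)
\]
is trivial. The dual group of $(K,+)$ is a vector space over $K$, with
$(a\chi)(t)=\chi(at)$. Choose a $K$-linear functional on it whose values $c_j$
at $\chi_1,\ldots,\chi_d$ are not all zero. If the displayed character is
trivial, then $\sum_jc_j/(s_k+u_j)=0$. This happens for only finitely many $k$,
so \eqref{eq:eigen} holds.

We now show by induction on $m$ that
\[
\Y_0,\ldots,\Y_{m-1},\ \mathcal K_m,\ldots,\mathcal K_d
\]
are independent under $\lambda$. We have just proved the case $m=0$. Given the
case $m$, let $\W$ be generated by all of these factors except $\mathcal K_m$.
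By Claim~\ref{cl:disjoint}, $\Y_m$ is weakly mixing over a factor $\Y'$ that is
independent of $\W$. Let $\psi\in L^\infty(\Y_m)$, and let $G$ be a product of
bounded functions, one from each factor generating $\W$. Applying
Claim~\ref{cl:wm} to each $\lambda_k$ and passing to the limit gives
\[
\int G\psi\,d\lambda=\int G\,\E(\psi\mid\Y')\,d\lambda
=\int G\,d\lambda\int\psi\,d\lambda .
\]
Thus $\Y_m$ is independent of $\W$, which is the case $m+1$. The case $m=d+1$
says that $\lambda$ is the product measure.
\end{proof}

\subsection{Reduction to the Flat Case}

We begin with products of linear factors.

\begin{claim}\label{cl:linear}
Let $h_1,\ldots,h_d$ be random characters, and let $u_1,\ldots,u_d\in K$ be
distinct. If $h_1$ is oscillating, then $\E_n\prod_{j=1}^dh_j(n+u_j)=0$.
\end{claim}

\begin{proof}
We may assume that $\sigma$ is a probability measure. Write $W(n)$ for the
product, put $h_0=\overline{h_1\cdots h_d}$, and define $a_j(s)$ by
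\eqref{eq:slopes}. By \eqref{eq:idem} and \eqref{eq:blowup},
\[
\cesE_nW(n)=\cesE_sW(s)C(s),\quad\text{where}\quad
C(s)=\cesE_n\prod_{j=0}^dh_j\bigl(n+a_j(s)\bigr).
\]
The mean vanishes on finite sets, so it suffices to prove that
$\|C(s)\|_{L^1(\sigma)}\to0$ as $s\to\infty$. Replacing $n$ by $n/t$ and using
$h_0\cdots h_d=1$, we obtain the free dilation parameter:
\begin{equation}\label{eq:free}
C(s)=\cesE_n\prod_{j=0}^dh_j\bigl(n+ta_j(s)\bigr)\qquad\text{for every }t\in K^*.
\end{equation}

Next we express $C(s)$ as a correlation in an additive system. Let
\[
Y=\Sigma\times(\mathbb S^1)^{\{0,\ldots,d\}\times K}.
\]
Let $S_u$ translate the index in $K$ by $u$, and let $\phi_j$ be the coordinate
indexed by $(j,0)$. With the convention $h_j(0)=1$, define a probability measure
$\mu$ on $Y$ by
\[
\int\Psi\,d\mu=\cesE_n\int\Psi\bigl(\xi,(h_j(n+u))_{j,u}\bigr)\,d\sigma(\xi)
\qquad(\Psi\in C(Y)).
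\]
It is invariant by \eqref{eq:affine}, and it projects to $\sigma$. By
\eqref{eq:free},
\[
\int\rho\,C(s)\,d\sigma=\int\rho\prod_{j=0}^dS_{ta_j(s)}\phi_j\,d\mu
\qquad(t\in K^*).
\]
This holds first for continuous $\rho$ on $\Sigma$, and then by approximation
for all $\rho\in L^\infty(\sigma)$.

Let $\mu=\int\mu_y\,d\mu(y)$ be the ergodic decomposition. Choose $\rho$ of
modulus one with $\rho\,C(s)=|C(s)|$. As a function on $Y$ it is invariant, so
it is constant on almost every ergodic component. Averaging over $t\in\Theta_N$
and applying Fatou's lemma gives
\[
\|C(s)\|_{L^1(\sigma)}\le\int\limsup_{N\to\infty}
\Bigl|\cesE_{t\in\Theta_N}\int\prod_{j=0}^dS_{ta_j(s)}\phi_j\,d\mu_y\Bigr|\,d\mu(y).
\]
Since $h_1$ is oscillating, \eqref{eq:basic} shows that the functions
$S_u\phi_1$, $u\in K$, are pairwise orthogonal in $L^2(\mu)$. By the mean
ergodic theorem, $\int\phi_1\,d\mu_y=0$ for almost every $y$.
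Claim~\ref{cl:slopes} now shows that the integrand tends to $0$ almost
everywhere as $s\to\infty$. We conclude by dominated convergence.
\end{proof}

We now allow a quadratic factor. Let $Q(n)=n^2+bn+c$ be irreducible, with root
$\theta$. Identify $K\cup\{\infty\}$ with the group $K(\theta)^*/K^*$ by sending
$n$ to the class of $n-\theta$ and $\infty$ to the identity. The resulting group
law is
\[
s*n=\frac{sn-c}{n+s+b}=s-\frac{Q(s)}{n+s+b}.
\]
For fixed $s\in K$, the map $n\mapsto-(n+s+b)/Q(s)$ is affine. Hence
\eqref{eq:affine} and \eqref{eq:idem} give
\begin{equation}\label{eq:star}
\cesE_s\cesE_nV(s*n)=\cesE_nV(n)
\end{equation}
for every bounded family $V$. Direct computation shows that
\[
Q(s*n)=\frac{Q(s)Q(n)}{(n+s+b)^2}
\quad\text{and}\quad
s*n+u=(s+u)\,\frac{n+u-\frac{Q(-u)}{s+u}}{n+s+b}.
\]

Let $g,h_1,\ldots,h_d$ be random characters, let $u_1,\ldots,u_d$ be distinct,
and put
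\begin{equation}\label{eq:W}
W(n)=g(Q(n))\prod_{j=1}^dh_j(n+u_j),\qquad h=g^2h_1\cdots h_d .
\end{equation}
Writing $v_j(s)=u_j-Q(-u_j)/(s+u_j)$, we obtain
\begin{equation}\label{eq:cocycle}
W(s*n)=W(s)\,g(Q(n))\,\overline{h(n+s+b)}\prod_{j=1}^dh_j\bigl(n+v_j(s)\bigr).
\end{equation}

\begin{claim}\label{cl:quadratic}
If $h_1$ is oscillating, then $\E_nW(n)=0$.
\end{claim}

\begin{proof}
The quadratic factor cancels when we multiply \eqref{eq:cocycle} by
$\overline{W(n)}$:
\[
W(s*n)\overline{W(n)}=W(s)\,\overline{h(n+s+b)}
\prod_{j=1}^dh_j\bigl(n+v_j(s)\bigr)\overline{h_j(n+u_j)} .
\]
Since $Q(-u_j)\ne0$, each $v_j$ is a nonconstant function of $s$. So, for all
but finitely many $s$, the point $u_1$ differs from $s+b$ and from every
$v_j(s)$. After we collect equal linear factors, $n+u_1$ carries exactly the
oscillating character $\overline{h_1}$. Claim~\ref{cl:linear} gives
\begin{equation}\label{eq:orth}
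\cesE_nW(s*n)\overline{W(n)}=0\quad\text{for all but finitely many }s.
\end{equation}

Fix $L$. Write $\E$ for the iterated mean $\E_{n_1}\cdots\E_{n_L}$, and put
$m_i=n_i*n_{i+1}*\cdots*n_L$. Repeated use of \eqref{eq:star} shows that a
$*$-product of consecutive variables is distributed according to our mean. In
particular, $\E\,W(m_i)=\E_nW(n)$. For $i<j$ we have
$m_i=(n_i*\cdots*n_{j-1})*m_j$, so
\[
\E\,W(m_i)\overline{W(m_j)}=\cesE_s\cesE_nW(s*n)\overline{W(n)}=0
\]
by \eqref{eq:orth}. Therefore
\[
\Bigl|\cesE_nW(n)\Bigr|^2\le\E\,\Bigl|\frac1L\sum_{i=1}^LW(m_i)\Bigr|^2=\frac1L .
\]
Letting $L\to\infty$ proves the claim.
\end{proof}

\subsection{Finishing the Argument}

\begin{claim}\label{cl:flat}
For $W$ and $h$ as in \eqref{eq:W}, the function $\E_nW(n)$ is the indicator of
a subset of $\{h=1\}$. The same holds if there is no quadratic factor and
$h=h_1\cdots h_d$.
\end{claim}

\begin{proof}
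By splitting $\Sigma$, we may assume that each of $g^2,h_1,\ldots,h_d$ is flat
or oscillating. If some $h_j$ is oscillating, then the average is $0$ by
Claim~\ref{cl:linear} or Claim~\ref{cl:quadratic}. So assume that every $h_j$ is
flat. If there is no quadratic factor, then the average is
$\E_nh(n)=\ch_{\{h=1\}}$, and we are done.

Otherwise, put $\Lambda=\E_nW(n)$ and apply \eqref{eq:star} and
\eqref{eq:cocycle}. By flatness, we may replace $h_j(n+v_j(s))$ by $h_j(n+s+b)$
in the inner average. This gives
\[
\Lambda=\cesE_s\Bigl[W(s)\,\cesE_ng(Q(n))\,\overline{g^2(n+s+b)}\Bigr].
\]
If $g^2$ is oscillating, then the inner average is $0$ by
Claim~\ref{cl:quadratic}, so $\Lambda=0$. If $g^2$ is flat, then the inner
average equals
\[
\Lambda_0=\cesE_ng(Q(n))\,\overline{g^2(n)}
\]
for every $s$, and hence $\Lambda=\Lambda\Lambda_0$. This calculation also
applies with $d=1$, $u_1=0$ and $h_1=\overline{g^2}$. In that case it says that
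$\Lambda_0=\Lambda_0^2$.

On the set where $\Lambda_0=0$, we have $\Lambda=0$. On the set where
$\Lambda_0=1$, we have $\E_n|g(Q(n))-g^2(n)|^2=0$. There we may replace
$g(Q(n))$ by $g^2(n)$ and each $h_j(n+u_j)$ by $h_j(n)$, which gives
$\Lambda=\E_nh(n)=\ch_{\{h=1\}}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:zeroone}]
Factor the $P_i$ and collect equal factors. Then $\prod_if_i(P_i(n))$ has the
form treated in Claim~\ref{cl:flat}, where $g$ and the $h_j$ are products of
powers of the coordinates $f_i$, and $h=\prod_if_i^{\deg P_i}$. So its average
is the indicator of a Borel set $\Sigma_0\subseteq\{h=1\}$. At the trivial tuple
the product equals $1$ for all $n$. If that tuple is an atom of $\sigma$, it
therefore lies in $\Sigma_0$. If not, we may add it to $\Sigma_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $T$ be any action of $(K^*)^r$, let $F\in L^2(\mu)$, and write
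$P(n)=(P_1(n),\ldots,P_r(n))$. The spectral theorem and
Theorem~\ref{thm:zeroone} give
\begin{equation}\label{eq:positive}
\cesE_n\langle T_{P(n)}F,F\rangle=\sigma_F(\Sigma_0)\ge\Bigl|\int F\,d\mu\Bigr|^2 .
\end{equation}
Take the system associated with $A$, and let $F=\ch_E$. The mean vanishes on
finite sets, so $\mu(E\cap T_{P(n)}^{-1}E)>0$ for infinitely many $n$. Now apply
\eqref{eq:corr} with $I=\{1,P(n)\}$ and $J=\{(1/q,\ldots,1/q)\}$, where $q$ is
the given element of $R_*$.
\end{proof}

\appendix
\numberwithin{equation}{section}
\numberwithin{thm}{section}

\section{Other examples}

Here we deduce Theorems~\ref{thm:color}--\ref{thm:quad} and record some further
applications.

\subsection{The Equations}

\begin{cor}\label{cor:two}
Let $(P_1,P_2,P_3)$ be an admissible triple of distinct rational functions. For
every two-coloring of $R_*$, there are $k\in K^*$ and $n\in K$ such that
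$kP_1(n)$, $kP_2(n)$ and $kP_3(n)$ are distinct elements of $R_*$ of the same
color.
\end{cor}

For example, suppose that $2$ is a nonzero square in $K$. This is the case for
$R=\Z[\sqrt2]$, and for $R=\F_p[t]$ with $p\equiv\pm1\pmod 8$. Then the three
polynomials in
\[
(n^2+2n-1)^2+(n^2-2n-1)^2=2(n^2+1)^2
\]
form an admissible triple. So $x^2+y^2=2z^2$ has a monochromatic solution in
distinct elements in every two-coloring of $R_*$. By Theorem~\ref{thm:main}, it
is also partition regular with respect to any two variables.

\begin{cor}\label{cor:conic}
Suppose that the characteristic is not $2$. Let $\mathcal Q(x,y,z)$ be a
nonsingular quadratic form over $K$ such that $\mathcal Q(x,0,z)$ is a product
of two nonproportional linear forms over $K$. Then every dense set
$A\subseteq R_*$ contains distinct $x,y$ with $\mathcal Q(x,y,z)=0$ for some
$z\in R_*$.
\end{cor}

The next result extends the theorem of Azevedo and Moreira \cite{AM} from $\Z$
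to all domains.

\begin{cor}\label{cor:level}
Suppose that the characteristic is not $2$. Let
$f_1,\ldots,f_\ell:R_*\to\mathbb S^1$ be completely multiplicative, and let
$\e>0$. Then \eqref{eq:pyth} has a solution in $R_*$ such that $f_i(x)$,
$f_i(y)$ and $f_i(z)$ are within $\e$ of $1$ for every $i$.
\end{cor}

\subsection{Proofs}

\begin{proof}[Proof of Corollary~\ref{cor:two}]
Let $A$ be a dense color class, take its system, and put $F=2\cdot\ch_E-1$.
Three signs $\epsilon_1,\epsilon_2,\epsilon_3$ are equal exactly when
$\frac14(1+\sum_{i<j}\epsilon_i\epsilon_j)=1$, and otherwise this expression is
$0$. So the set on which the three functions $T_{P_i(n)}F$ agree has measure
\[
\frac14\Bigl(1+\sum_{i<j}\bigl\langle T_{P_i(n)/P_j(n)}F,F\bigr\rangle\Bigr).
\]
Each $P_i/P_j$ is admissible. By \eqref{eq:positive}, the mean of this quantity
is at least $1/4$. It is therefore positive for some $n$ at which the $P_i(n)$
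are distinct and nonzero. Now apply \eqref{eq:corr} to $E$ or to
$X\setminus E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:color}]
By passing to a countably infinite subring, we may assume that $R$ is countable.
Let
\[
P_1(n)=n^2-\tfrac14,\qquad P_2(n)=n,\qquad P_3(n)=n^2+\tfrac14 .
\]
Since $P_1$ splits, this triple is admissible. The assertion about two colors
follows from \eqref{eq:param} and Corollary~\ref{cor:two}.

For a pair of variables with indices $i\ne j$, apply Theorem~\ref{thm:main} with
$r=1$ to $P_i/P_j$ and a dense color class. We obtain $n$ and $k$ such that $k$
and $kP_i(n)/P_j(n)$ have the same color. We can choose $n$ so that the three
values $P_l(n)$ are distinct and nonzero, and then choose $k$ so that every
$kP_l(n)/P_j(n)$ lies in $R_*$. These three elements solve \eqref{eq:pyth}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conic} and Theorem~\ref{thm:pairs}]
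The line $y=0$ meets the conic $\mathcal Q=0$ transversally in two rational
points. In particular, the conic is isomorphic to the projective line over $K$.
Consider the nonconstant function $y/x$ on it. Its zeros are rational. Its poles
lie on the line $x=0$, so they are either rational or form one closed point of
degree two.

At least one of the two points with $y=0$ has $x\ne0$, and there $y/x$ has a
simple zero. Choose a coordinate $n$ that puts this point at infinity. After
multiplying $n$ by a constant, we have $y/x=P(n)$ with $P$ admissible of degree
$-1$. Also $z/x=P'(n)$ for a nonzero rational function $P'$.

Apply Theorem~\ref{thm:main} to $P$. Choose $n$ so that $P(n)\ne1$ and $P'(n)$ is
defined and nonzero, and choose $k$ so that $kP'(n)\in R_*$. Then
$(k,kP(n),kP'(n))$ is the required solution. Theorem~\ref{thm:pairs} is the case
$\mathcal Q=ax^2+by^2-cz^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
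Take the ergodic system associated with $A$, and let $F=\ch_E$. Choose a
\Folner{} sequence $(\Phi_N)$ along which $B$ has density $\beta>0$ and the weak
limit
\[
G=\lim_{N\to\infty}\cesE_{w\in\Phi_N}\ch_B(w)\,T_{1/w}F
\]
exists in $L^2(\mu)$. Then $\int G\,d\mu=\beta\mu(E)$. As in \cite{LMM}, the
average over $w$ removes the weakly mixing part. Indeed, $\langle G,H\rangle=0$
whenever $H$ is orthogonal to all eigenfunctions, so $G$ lies in their closed
span.

Put $q(n)=(n^2-\frac14)/(n^2+\frac14)$ and $p(n)=n/(n^2+\frac14)$. The pair
$(q,p)$ is admissible, with degrees $0$ and $-1$, and $q^2+p^2=1$. Consider the
bounded linear functional
\[
\Lambda(H)=\cesE_n\int F\cdot T_{q(n)}F\cdot T_{p(n)}H\,d\mu
\qquad(H\in L^2(\mu)).
\]
Suppose that $H$ is an eigenfunction with eigenvalue $g\in\M$. Then, for some
$\rho\in L^1(\sigma_F)$,
\[
\Lambda(H)=\cesE_n\int\rho(f)\,f(q(n))\,g(p(n))\,d\sigma_F(f).
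\]
Apply Theorem~\ref{thm:zeroone} to $\sigma_F\times\delta_g$. The set $\Sigma_0$
contains only pairs whose second coordinate is trivial, so $\Lambda(H)=0$ if
$g\ne1$. If $g=1$, then $H$ is constant by ergodicity. Thus, by
\eqref{eq:positive},
\[
\Lambda(G)=\int G\,d\mu\cdot\cesE_n\langle T_{q(n)}F,F\rangle\ge\beta\mu(E)^3>0 .
\]
By the definition of $G$, there are $n\in K$ and $w\in B$ with
$\int F\cdot T_{q(n)}F\cdot T_{p(n)/w}F\,d\mu>0$. By \eqref{eq:corr}, there is $k$
such that $z=k$, $x=kq(n)$ and $y=kp(n)/w$ all lie in $A$. These satisfy
$x^2+y^2w^2=z^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:level}]
Extend each $f_i$ to an element of $\M$, and let $P_1,P_2,P_3$ be as in the
proof of Theorem~\ref{thm:color}. The image of our mean under
$n\mapsto(f_i(P_j(n)))_{i,j}$ defines a probability measure on
$(\mathbb S^1)^{3\ell}$. By Theorem~\ref{thm:zeroone} with $\sigma$ a point mass,
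all of its Fourier coefficients are $0$ or $1$. It is therefore the Haar measure
of a closed subgroup, and it charges every neighborhood of the identity.

Hence there is $n$ such that every $P_j(n)$ is nonzero and every $f_i(P_j(n))$
is within $\e/2$ of $1$. Let $k_0\in R_*$ be a common denominator of the
$P_j(n)$. By Dirichlet's approximation theorem, some power $k$ of $k_0$, with
positive exponent, has every $f_i(k)$ within $\e/2$ of $1$. Then
$(kP_1(n),kP_2(n),kP_3(n))$ is the required triple.
\end{proof}

\end{document}
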